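\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\g{{\mathfrak g}}
\def\cO{{\mathcal O}}
\def\sec{{\rm sec}}
\def\dist{{\rm dist}}
\def\diag{{\rm diag}}
\def\Ad{{\rm Ad}}
\def\la{\langle}
\def\ra{\rangle}

\title{Positive Sectional Curvature on the Product\\ of Two Complex Projective Planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that $\C P^2\times \C P^2$ carries a Riemannian metric of positive sectional curvature. To our knowledge, it is the first positively curved closed manifold with a Betti number larger than two. As an application we find, among the circle quotients of $S^5\times S^5$, infinitely many homotopy equivalent but pairwise non-homeomorphic simply connected manifolds with bounded, almost nonnegative curvature which are uniformly positively pinched transversally to a free circle action.
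\end{abstract}

\section{Introduction}

One of the oldest problems in Riemannian geometry is to decide which closed manifolds carry metrics of positive sectional curvature. For simply connected manifolds no obstruction is known which separates positive from nonnegative curvature. The natural test cases are therefore the manifolds on which nonnegative curvature comes for free. The generalized Hopf problem asks which products, and which symmetric spaces of higher rank, can be positively curved.

Let us review what is known. For a long time the only simply connected examples apart from the rank one symmetric spaces occurred in dimensions $6$, $7$, $12$, $13$ and $24$, and none of them was a product (see the survey [Zi]). In dimension eight, Dessai ([De]) showed that a simply connected positively curved manifold with an effective isometric action of a $2$-torus has Euler characteristic $2$, $3$ or $5$.

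The picture changed when Brendle and Hung ([BH]) found a positively curved metric on $S^2\times S^2$, by perturbing a metric of Cheeger and M\"uter ([Ch], [M\"u]) to third order. Fang and Wu ([FW]) then gave a proof which needs only second variations. Guo, Fang and Lu treated $S^2\times S^3$ and $S^3\times S^3$ ([GFL1], [GFL2]), and Ottenburger ([Ot]) treated circle bundles over $S^2\times S^2$. There are now also examples on exotic spheres, see e.g.\ [HLY], [GG]. In all these examples, old and new, every Betti number is at most two, and those of dimension eight are homeomorphic to rank one symmetric spaces. Our main result is the following.

\begin{theorem}\label{main}
The manifold $\C P^2\times \C P^2$ admits a Riemannian metric of positive sectional curvature.
\end{theorem}

This manifold has $b_4=3$ and Euler characteristic $9$.

Our setting resembles the one used by Dessai, Klaus and Tuschmann ([DKT], compare [WZ], [KPT]) to study moduli spaces of nonnegatively curved metrics. They fix the free Hopf action of $T^2$ on a product of two odd-dimensional spheres and obtain their metrics by Riemannian submersion. They then vary a circle subgroup, and play a topological finiteness theorem against an invariant which is unbounded along the family. We use this strategy for $S^5\times S^5$ in Corollary \ref{cor}. A submersion construction also gives the initial metric for Theorem \ref{main}, but the removal of its flat planes requires other tools.

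The flat planes form two families. The first consists of the flat planes of the submanifolds $\C P^1\times\C P^1$. The second has no counterpart in $S^2\times S^2$, and we remove it by a deformation which keeps the full $SU(3)$-symmetry. For the first family we use two ideas of Fang and Wu: a tensor whose second variation is positive away from a hypersurface, and an anisotropic deformation which moves the flats across this hypersurface. In [FW] the latter rests on the positive curvature of $SO(3)$ and on an explicit Euler top. Neither is available for $SU(3)$. We replace them by a stability argument and by an averaging argument over a maximal torus.

Varying the circle subgroup as in [DKT] then gives

\begin{corollary}\label{cor}
There are $\delta>0$ and closed simply connected Riemannian $9$-manifolds $M_1,M_2,\dots$ with free isometric circle actions such that
\begin{enumerate}
\item the $M_j$ are homotopy equivalent and pairwise non-homeomorphic,
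\item $-1/j\le \sec\le 1$ on $M_j$, and $\sec\ge\delta$ on all planes orthogonal to the orbits.
\end{enumerate}
\end{corollary}

We do not obtain $\sec\geq\delta$ on all planes. Thus the corollary does not answer the finiteness question [KPT, Question 1.1] for a positive lower curvature bound.

Section 2 describes the initial metric and the second variation, and Section 3 contains the proofs of the theorem and the corollary.

\section{Preliminaries}

\subsection{The initial metric}\label{initial}
Let $M=(S^5\times S^5)/T^2=\C P^2\times\C P^2$, with the diagonal action of $G=SU(3)$. On the Lie algebra $\g$ we use $\la u,v\ra=-\frac12{\rm tr}(uv)$. With the matrix units $I_{jk}$ we put
$$\sigma_1=i(I_{12}+I_{21}),\quad \sigma_2=I_{12}-I_{21},\quad \sigma_3=i(I_{11}-I_{22}),$$
$$e_j=i(I_{j3}+I_{3j}),\quad f_j=I_{j3}-I_{3j}\qquad (j=1,2).$$
These vectors form an orthonormal basis of the orthogonal complement $\mathfrak m$ of the Lie algebra of the circle $S=\{\diag(z,z,z^{-2})\}$. Let $\cO$ be the adjoint orbit of $\sigma_2$. Its elements have the eigenvalues $i,-i,0$ and are therefore regular.

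For $v\in\g$ let $K_v$ and $J_v$ be the vector fields on $M$ generated by $(v,v)$ and $(v,-v)$. We describe a covector on $M$ by its moments $\mu_1,\mu_2\in\g$ with respect to the two factors, and put $\mu=\mu_1+\mu_2$. The moment of a unit covector on $\C P^2$ lies in $\cO$.

Let $g$ be the metric for which
$$S^5\times S^5\times G\to M,\qquad (x,y,\gamma)\mapsto([\gamma x],[\gamma y]),$$
is a Riemannian submersion. Its dual metric is
\begin{equation}\label{dual}
g^*=|\mu_1|^2+|\mu_2|^2+|\mu|^2 .
\end{equation}

Let $o=[1:0:0]$. The curve $c(\alpha)=(e^{\alpha\sigma_2}o,e^{-\alpha\sigma_2}o)$, $0\le\alpha\le\pi/4$, meets every $G$-orbit once, so we may regard $\alpha$ as a function on $M$. It is smooth on $M_{\rm reg}=\{0<\alpha<\pi/4\}$, and
$$w:=\cos4\alpha=2|\la x,y\ra|^2-1$$
is smooth on all of $M$. At a regular point $c(\alpha)$ the isotropy group is $S$, the tangent space is $\R\partial_\alpha\oplus\mathfrak m$, and $g=2\,d\alpha^2+\la P_\alpha\,\cdot,\cdot\ra$. The operator $P_\alpha$ has the eigenvalues $A,B,C$ on $\sigma_3,\sigma_1,\sigma_2$, the eigenvalue $D$ on $e_1,f_1$, and the eigenvalue $E$ on $e_2,f_2$. By (\ref{dual}),
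\begin{equation}\label{eigen}
\begin{gathered}
\frac1A=1+\frac1{2\sin^22\alpha},\qquad \frac1B=1+\frac1{2\cos^22\alpha},\qquad C=\frac23,\\
\frac1D=1+\frac1{2\cos^2\alpha},\qquad \frac1E=1+\frac1{2\sin^2\alpha}.
\end{gathered}
\end{equation}

We shall use two further isometries which fix $c$. One is complex conjugation $\tau$. The other is $\iota(p_1,p_2)=(dp_2,dp_1)$, where $d=\diag(-1,1,-1)$. They act on $T_{c(\alpha)}M$ with the following signs:
\begin{equation}\label{signs}
\begin{array}{c|cccc}
&\partial_\alpha,\ f_1&\sigma_3,\ e_1&\sigma_1,\ e_2&\sigma_2,\ f_2\\ \hline
\tau&+&-&-&+\\
\iota&+&+&-&-
\end{array}
\end{equation}

\subsection{Flat planes}\label{flats}
It is convenient to regard the sectional curvature of any metric as a function on the Grassmann bundle $\mathcal G={\rm Gr}_2(T^*M)$, using that metric to identify covectors with vectors.

Let $Z\subset\mathcal G$ be the set of planes spanned by two covectors with moments $(n_1,0)$ and $(0,n_2)$, where $n_1,n_2\in\cO$ commute. It is the disjoint union of two compact submanifolds. On $Z_1$ we have $n_2=\pm n_1$. On $Z_2$ the pair $(n_1,\pm n_2)$ is conjugate to $(\diag(i,-i,0),\diag(0,i,-i))$.

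The base points of the covectors on $\C P^2$ with a given moment $n\in\cO$ form a closed geodesic $\Gamma_n$. For the diagonal pair above, the maximal torus of $G$ is transitive on $\Gamma_{n_1}\times\Gamma_{n_2}$. Hence $Z_2$ is a single $G$-orbit.

\begin{lemma}\label{growth}
There is a constant $c_0>0$ with $\sec_g\ge c_0\,\dist(\cdot,Z)^2$ on $\mathcal G$.
\end{lemma}

\begin{proof}
Let $\xi=(\xi_1,\xi_2)$ and $\eta=(\eta_1,\eta_2)$ be covectors which are orthonormal for the product metric. By O'Neill's formula, the curvature of their span is at least a fixed multiple of
$$|\xi_1\wedge\eta_1|^2+|\xi_2\wedge\eta_2|^2+|[\mu(\xi),\mu(\eta)]|^2 .$$
The first two terms vanish precisely on the manifold of mixed planes, that is, planes with a basis $(\xi_1,0),(0,\eta_2)$. A nearby plane has a basis with $\xi_2\perp\eta_2$ and $\eta_1\perp\xi_1$, where $\xi_2,\eta_1$ are small. So these two terms control the squared distance to the mixed planes.

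On mixed planes the last term is $|[n_1,n_2]|^2$. Since $n_2$ is regular, $|[n_1,n_2]|$ controls the distance from $n_1$ to the six points of $\cO$ which commute with $n_2$. The moment map from the unit cotangent bundle of $\C P^2$ to $\cO$ is a submersion. Hence on mixed planes $|[\mu(\xi),\mu(\eta)]|$ controls the distance to $Z$. As this function is Lipschitz on $\mathcal G$, the lemma follows from the triangle inequality.
\end{proof}

Along $c$ let $\xi$ and $\eta$ be the covectors with moments $(\sigma_2,-\sigma_2)$ and $\frac13(\sigma_2,\sigma_2)$. They are dual to $\partial_\alpha$ and $K_{\sigma_2}$, and
\begin{equation}\label{moments}
\mu(\xi)=0,\qquad \mu(\eta)=\tfrac23\sigma_2 .
\end{equation}
The set $Z_1$ consists of the translates of ${\rm span}(\xi,\eta)$ by elements $\gamma\in G$. We call $n=\Ad_\gamma\sigma_2$ the \emph{axis} of such a plane. It is well defined up to sign. Over $M_{\rm reg}$ the sign is determined as well, and we get a smooth map $n:M_{\rm reg}\to\cO$. The part of $Z_1$ over $M_{\rm reg}$ is the image of a smooth section of $\mathcal G$, and it is dense in $Z_1$.

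By a \emph{flat} we mean an immersion $\R^2\to M$ which maps all straight lines to geodesics. A flat is totally geodesic, and its coordinate fields are parallel. The planes of $Z_1$ are the tangent planes of the tori $\Gamma_n\times\Gamma_n$, parametrized by
\begin{equation}\label{tori}
(\alpha,\beta)\mapsto \gamma\, e^{\beta\sigma_2}c(\alpha).
\end{equation}
These are flats of $g$. Indeed, for $\gamma=1$ the torus is a component of the common fixed point set of $\tau$ and $\diag(-1,-1,1)$, and its induced metric is $2\,d\alpha^2+\frac23\,d\beta^2$.

We call a metric on $M$ \emph{adapted} if the following two conditions hold.
\begin{enumerate}
\item[(i)] Every plane of $Z_1$ is tangent to a flat all of whose tangent planes lie in $Z_1$.
\item[(ii)] Near $Z_1$ one has $\sec\ge c_1\,\dist(\cdot,Z_1)^2$ for some $c_1>0$.
\end{enumerate}
Thus $g$ is adapted.

\begin{lemma}\label{stable}
Let $g_t$ be a smooth family of metrics which satisfy {\rm(i)}, and let $g_0$ be adapted. Then for small $|t|$ the metrics $g_t$ satisfy {\rm(ii)}, on a neighbourhood of $Z_1$ which does not depend on $t$.
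\end{lemma}

\begin{proof}
The function $\sec_{g_t}$ vanishes on $Z_1$. By the Codazzi equation for the flats, its derivative along the fibres of $\mathcal G\to M$ vanishes there too. Over $M_{\rm reg}$ the fibres are transversal to $Z_1$. By density, all points of $Z_1$ are therefore critical. The normal Hessian is positive definite for $t=0$, hence for small $|t|$.
\end{proof}

\subsection{The second variation}\label{second}
We recall the framework of [BH, Section 2] and [FW, Section 2]. Let $g_t$ be a smooth family of metrics and $Z'\subset\mathcal G$ a compact submanifold. Assume that $\sec_{g_0}$ and $\partial_t\sec_{g_t}|_{t=0}$ vanish on $Z'$, and that $\sec_{g_0}\geq c_1\dist(\cdot,Z')^2$ near $Z'$. For $z\in Z'$ the point $(z,0)$ is then critical for the function $\sec_{g_t}$ on $\mathcal G\times\R$. Let $q_z$ be the quadratic term of its Taylor expansion, and put
$$b(z)=\min_{y\in T_z\mathcal G}q_z(y,1).$$
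The space $T_zZ'$ lies in the kernel of $q_z$, so it suffices to minimize over a complement of it. On such a complement $q_z(\cdot,0)$ is positive definite. Consequently $b$ depends continuously on $z$ and on any further smooth parameters. It does not change if we work in ${\rm Gr}_2(TM)$ instead of $\mathcal G$. We need three more facts.

\medskip\noindent
(a) \emph{If $b>0$ on $Z'$, then $\sec_{g_t}>0$ on a fixed neighbourhood of $Z'$ for all small $t\ne0$.} Indeed, $q_z$ is then uniformly positive definite in $t$ and the normal directions, and Taylor's formula applies.

\medskip\noindent
(b) \emph{If a compact group preserves all $g_t$ and fixes $z$, the minimum is attained at a fixed vector $y$.} This follows by averaging, since $q_z(\cdot,1)$ is convex.

\medskip\noindent
(c) \emph{If $z$ is tangent to a flat of $g_0$ with coordinates $\alpha,\beta$, the first variation of $\sec(z)$ in the direction of a symmetric tensor $k$ is}
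\begin{equation}\label{L}
Lk=\frac{\partial_\alpha\partial_\beta k_{\alpha\beta}-\frac12\partial_\alpha^2k_{\beta\beta}-\frac12\partial_\beta^2k_{\alpha\alpha}}{|\partial_\alpha\wedge\partial_\beta|^2}.
\end{equation}
This is the linearized Gauss equation. In particular, adding $t^2k$ to $g_t$ adds $Lk$ to $b$.

\subsection{The tensors of Fang and Wu}
For $p\in\C P^2$ let $\pi(p)=i(2\,{\rm pr}_p-\frac23{\rm Id})\in\g$, where ${\rm pr}_p$ is the orthogonal projection onto the line $p$. Let $V_\pm$ be the vector fields on $M$ whose values at $(p_1,p_2)$ are those of $K_{\pi(p_2)\pm\pi(p_1)}$. Given an adapted metric $\tilde g$ and $v\in\g$, we put
$$h_v=V_+^\flat\odot K_v^\flat-V_-^\flat\odot J_v^\flat,\qquad k_v=2F\cdot(K_v^\flat)^2,\qquad F=\frac34\Big(w-\frac1{2-w}\Big).$$
Here $\flat$ refers to $\tilde g$, and $\omega\odot\omega'=\frac12(\omega\otimes\omega'+\omega'\otimes\omega)$. These tensors extend those of [FW, (5)] from $S^2\times S^2$ to $M$.

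We have $\la n,\pi(p)\ra=0$ for $p\in\Gamma_n$. Hence every covector in a plane of $Z_1$ annihilates $V_\pm$, and $h_v$ restricts to zero on the flats in (i). By (\ref{L}) the first variation of $\tilde g+th_v+t^2k_v$ vanishes on $Z_1$. Let $b_{\tilde g,v}$ denote the function $b$ of this family.

\begin{proposition}\label{gain}
\begin{enumerate}
\item Let $\tilde g$ be an adapted metric whose flats in {\rm(i)} are the tori $(\ref{tori})$. If $z\in Z_1$ has axis $n$, then $b_{\tilde g,v}(z)=\la v,n\ra^2\,b_{\tilde g,n}(z)$.
\item For the initial metric, $b_{g,n}(z)=\dfrac{11-w}{3(4+w)}>0$.
\end{enumerate}
\end{proposition}

The second part reduces to [FW, Proposition 2.1]. Since that paper is recent, we reproduce its computation.

\begin{proof}
By continuity we may assume that $z$ lies over $M_{\rm reg}$. We may then minimize along the fibre of the Grassmann bundle.

1. By the Gauss and Codazzi equations, the terms of $q_z$ which involve $t$ are determined by the induced metric of the torus and by the first variation $\dot{\rm II}$ of its second fundamental form. Let $X,Y$ be tangent to the foliation of $M_{\rm reg}$ by the tori, and let $N$ be normal. Then
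$$2\tilde g(\dot{\rm II}(X,Y),N)=(\nabla_Xh_v)(Y,N)+(\nabla_Yh_v)(X,N)-(\nabla_Nh_v)(X,Y),$$
and $(\nabla_Nh_v)(X,Y)=-h_v(\nabla_NX,Y)-h_v(X,\nabla_NY)$. So only the values $k_v(X,Y)$ and
$$2h_v(X,\cdot)=K_v^\flat(X)\,V_+^\flat-J_v^\flat(X)\,V_-^\flat$$
along the given torus matter. Both moments of $X^\flat$ are multiples of $n$. Hence these values do not change if $v$ is replaced by $\la v,n\ra n$, and the claim follows.

2. We may assume that $n\in\mathfrak{su}(2)$. The family is then $S$-invariant. By (b) we may compute in the totally geodesic fixed point component $\C P^1\times\C P^1$. We identify $\C P^1$ with the unit sphere of $\mathfrak{su}(2)=\R^3$, where $[u,u']=2u\times u'$. We work with the family
$$2g+th_n+t^2F\cdot(K_n^\flat)^2,$$
whose function $b$ equals $b_{g,n}/8$.

Put $\theta=2\alpha$. In this proof $s=\sin\theta$, $c=\cos\theta$, and primes denote derivatives in $\theta$. Write $p_1=cq_1-sq_2$ and $p_2=cq_1+sq_2$ with a positive orthonormal frame $q_1,q_2,q_3$. We may take $n=q_3$. The fields $X_i=\frac12K_{q_i}$ and $X_4=\partial_\theta$ satisfy $[X_1,X_2]=X_3$ cyclically and $[X_i,X_4]=0$. In this frame
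$$2g=\diag(a_1,a_2,\tfrac13,1),\qquad a_1=\frac{s^2}{2-w},\qquad a_2=\frac{c^2}{2+w},$$
and $z$ is spanned by $X_3,X_4$. With $m_i=a_i'/(2a_i)$, the normal connection of the torus is
$$\nabla_3X_1=\tfrac43a_1X_2,\qquad\nabla_3X_2=-\tfrac43a_2X_1,\qquad\nabla_4X_i=m_iX_i .$$
The nonzero mixed components of $h_n$ along the torus are $h_{31}=\varphi_1:=a_1c/3$ and $h_{42}=\varphi_2:=a_2s$. Put $\varphi_3=(\varphi_1'-\varphi_2)/2$. By the Koszul formula, the scalar products of $\dot{\rm II}$ with $(X_1,X_2)$ are
$$\dot{\rm II}_{33}=(0,\varphi_1),\qquad \dot{\rm II}_{34}=(\varphi_3,0),\qquad \dot{\rm II}_{44}=(0,\varphi_2').$$

Consider the curvature numerator of the pair $X_3+x_1X_1+x_2X_2$ and $X_4+y_1X_1+y_2X_2$. By the Gauss and Codazzi equations, the quadratic terms which involve $t$ are $\kappa t^2+2t(\rho_1x_1+\rho_2y_2)$, where
$$\kappa=\frac{\varphi_3^2}{a_1}-\frac{\varphi_1\varphi_2'}{a_2}-\frac{F''}{18},$$
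$$\rho_1=-\tfrac43a_1\varphi_2'-\varphi_3'+m_1\varphi_3,\qquad \rho_2=-\tfrac43a_2\varphi_3+\varphi_1'-m_2\varphi_1 .$$
The isometry $\iota$ shows that the remaining quadratic terms do not couple $(x_1,y_2)$ with $(x_2,y_1)$. So we may put $x_2=y_1=0$. With $\ell=\frac12(\frac13-a_1+a_2)$, their matrix $H$ in $(x_1,y_2)$ has the entries
\begin{align*}
H_{11}&=-a_1(m_1'+m_1^2)=\frac{s^2(5+2w)}{(2-w)^3},\\
H_{12}&=a_1(m_1-\tfrac43a_2m_2)+m_2\ell-m_1(\ell-\tfrac13)=\frac{sc\,(8+5w)}{3(2+w)(2-w)^2},\\
H_{22}&=\ell+\tfrac43a_2(\ell-\tfrac13)=\frac{c^2(16+12w-w^2)}{9(2+w)^2(2-w)}.
\end{align*}
We substitute $\varphi_1'=\frac{sw(5-w)}{6(2-w)^2}$ and $\varphi_2'=\frac{cw(5+w)}{2(2+w)^2}$ and obtain
$$H^{-1}\rho=\frac{\big(c(5w^2+4w+8),\ 3s(2w^2+7w+2)\big)}{6(1+w)(4+w)},\qquad \kappa-\rho^TH^{-1}\rho=\frac{11-w}{72(4+w)}.$$
Dividing by $|X_3\wedge X_4|^2=\frac13$ and multiplying by $8$ gives the claim.
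\end{proof}

\section{Proofs of Theorem \ref{main} and Corollary \ref{cor}}

We first remove $Z_2$ without disturbing $Z_1$. Proposition \ref{gain} then gives a positive second variation on $Z_1$, except where the axis is orthogonal to $v$. To deal with those planes we bend the flats, so that the axis moves along each flat and a suitable function of it becomes convex.

\begin{proposition}\label{remove}
There is a $G$-invariant adapted metric $\hat g$, obtained from $g$ by changing the functions $A$ and $B$ near $\alpha=\pi/6$, with the following properties. Its curvature is positive on $\mathcal G\setminus Z_1$, the tori $(\ref{tori})$ are flats, and $b_{\hat g,n}(z)>0$ for every $z\in Z_1$ with axis $n$.
\end{proposition}

\begin{proof}
Let $g_t$ arise from $g$ by replacing $A,B$ with $A+tA_1$, $B+tB_1$. The functions $A_1,B_1$ are supported near $\pi/6$ and will be chosen below. The metrics $g_t$ are invariant under $G$, $\tau$ and $\iota$. Hence the tori (\ref{tori}) remain totally geodesic, and their induced metric is unchanged. By Lemma \ref{stable}, $g_t$ satisfies (ii) on a fixed neighbourhood of $Z_1$ for small $|t|$. By Proposition \ref{gain} and continuity, $b_{g_t,n}>0$.

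In view of Lemma \ref{growth} and (a), it remains to show that the curvature and its first variation vanish on $Z_2$, and to choose $A_1,B_1$ such that $b>0$ there. It suffices to do this at one point of the orbit $Z_2$.

In the rest of the proof $P,A,B$ refer to $g_t$, and primes denote derivatives in $\alpha$. At $c(\alpha)$ consider
$$X=x\sigma_3+\sqrt2\,e_1,\qquad Y=y\sigma_1+\sqrt2\,e_2,$$
and define six functions of $(\alpha,x,y,t)$ by
$$m=xy+1,\qquad \nu=x+y,\qquad u_1=A-D,\qquad u_2=B-E,$$
$$r_1=x^2A'+2D',\qquad r_2=y^2B'+2E'.$$
By (\ref{eigen}) all of them vanish at the base point $(\pi/6,1,-1,0)$, where
$$A=D=\tfrac35,\qquad B=E=\tfrac13,\qquad C=\tfrac23 .$$
We have
$$[\sigma_3,\sigma_1]=-2\sigma_2,\qquad[e_1,e_2]=-\sigma_2,$$
$$[\sigma_3,e_2]=[e_1,\sigma_1]=f_2,\qquad[\sigma_3,e_1]=[\sigma_1,e_2]=-f_1,$$
and therefore
\begin{align*}
T_0&:=[X,Y]=-2m\,\sigma_2+\sqrt2\,\nu f_2,\\
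T_1&:=[X,PY]=-2(Em+u_2xy)\,\sigma_2+\sqrt2\,(E\nu+u_2y)f_2,\\
T_2&:=[PX,Y]=-2(Dm+u_1xy)\,\sigma_2+\sqrt2\,(D\nu+u_1x)f_2,
\end{align*}
as well as $[X,PX]=\sqrt2\,xu_1f_1$ and $[Y,PY]=\sqrt2\,yu_2f_1$. We combine the curvature formula for homogeneous spaces [Be, 7.30] with the Gauss equation for the orbit. As $\la P'X,Y\ra=0$, the curvature numerator of $X,Y$ equals
\begin{equation}\label{numerator}
\begin{split}
&-\tfrac34\la PT_0,T_0\ra+\tfrac12\la T_0,T_1+T_2\ra+\tfrac14\la P^{-1}(T_1-T_2),T_1-T_2\ra\\
&\qquad-\la P^{-1}[X,PX],[Y,PY]\ra-\tfrac18\,r_1r_2 .
\end{split}
\end{equation}

This is a quadratic form in the six functions, with smooth coefficients. So it vanishes at the base point, together with its differential. The corresponding plane $z$ has zero curvature for $g$ and does not contain $\partial_\alpha$. It therefore lies in $Z_2$, and the curvature and its first variation vanish on $Z_2$.

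Let $Q$ be the quadratic form on $\R^6$ obtained by freezing the coefficients in (\ref{numerator}) at the base point. It does not depend on $A_1,B_1$. On the hyperplane $m=0$ it is
\begin{align*}
Q={}&-\tfrac32E\nu^2+\nu\big((D+E)\nu+u_1-u_2\big)+\frac{(u_1-u_2)^2}{C}\\
&+\frac{\big((D-E)\nu+u_1+u_2\big)^2}{2E}+\frac{2u_1u_2}{D}-\frac{r_1r_2}8\\
={}&\tfrac{27}{50}\nu^2+\tfrac15\nu(9u_1-u_2)+3u_1^2+3u_2^2+\tfrac{10}3u_1u_2-\tfrac18r_1r_2\\
={}&\tfrac{27}{50}\Big(\nu+\tfrac5{27}(9u_1-u_2)\Big)^2+\tfrac32\Big(u_1+\tfrac{11}9u_2\Big)^2+\tfrac{20}{27}u_2^2-\tfrac18r_1r_2 .
\end{align*}
Thus $Q$ is positive definite on the four-dimensional subspace $U$ given by $m=0$ and $r_1=-r_2$.

Let $U_0\subset\R^6$ be spanned by the derivatives of the six functions with respect to $\alpha,x,y$ at the base point. Then $\dim U_0\le3$, and $Q\ge0$ on $U_0$ because $\sec_g\geq 0$. By dimension, $U$ contains a vector $e\ne0$ which is $Q$-orthogonal to $U_0$. It follows that
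\begin{equation}\label{coset}
Q\ge Q(e)>0\quad\text{on }\ e+U_0 .
\end{equation}
At the base point $dm=dy-dx$ and $d\nu=dx+dy$, so the coset $e+U_0$ contains a vector with $m=\nu=0$. On the other hand, the derivative of the six functions with respect to $t$ is $(0,0,A_1,B_1,A_1',B_1')$. We choose the $1$-jets of $A_1,B_1$ at $\pi/6$ so that this vector lies in $e+U_0$.

Finally, $\tau$ and $\iota$ fix $z$. By (\ref{signs}), their common fixed subspace in $T_z{\rm Gr}_2(TM)$ has dimension four. It is spanned by the variations of $\alpha,x,y$ and by the vector generated by $f_1\in\g$, which is tangent to $Z_2$. Hence (b) and (\ref{coset}) give $b(z)>0$. We take $\hat g=g_t$ for a small $t\neq0$.
\end{proof}

The next lemma provides the motion of the axis. For a symmetric endomorphism $\Lambda$ of $\g$, let $W$ be the vector field on $\cO$ given by $W(n)=[\Lambda n,n]$.

\begin{lemma}\label{convex}
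There are $v\in\g$, a symmetric endomorphism $\Lambda$ and $\psi\in C^\infty(\cO)$ such that $W(W\psi)>0$ on $\cO\cap v^\perp$.
\end{lemma}

\begin{proof}
Write $\g=\mathfrak t\oplus\g_1\oplus\g_2\oplus\g_3$, where $\mathfrak t$ is the Lie algebra of a maximal torus $T$ and the $\g_j$ are the root planes. Choose $v=v_0+v_1+v_2+v_3$ such that $v_1,v_2,v_3\neq0$ and $v_0$ is orthogonal to none of the six points of $\cO\cap\mathfrak t$. The $T$-average of the quadratic form $\la v,n\ra^2$ is
$$\bar q(n)=\la v_0,n_0\ra^2+\tfrac12\sum_{j=1}^3|v_j|^2|n_j|^2,$$
and it is positive on $\cO$.

Let $a\in\mathfrak t$ generate a dense subgroup of $T$. It acts on quadratic forms by a skew-symmetric operator whose kernel consists of the $T$-invariant forms. The image of this operator therefore consists of the forms with average zero. Hence there is a symmetric $\Lambda$ with
$$\la W(n),a\ra=\la\Lambda n,[n,a]\ra=\bar q(n)-\la v,n\ra^2 .$$
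The function $l(n)=\la n,a\ra$ thus satisfies $Wl>0$ on the compact set $\cO\cap v^\perp$. For $\psi=e^{Rl}$ we have $W(W\psi)=\big(R^2(Wl)^2+R\,W(Wl)\big)\psi$, which is positive there if $R$ is large.
\end{proof}

We fix $v,\Lambda,\psi$ as in the lemma and define metrics $\hat g_\varepsilon$ by
$$\hat g_\varepsilon^{\,*}=\hat g^*+\tfrac32\,\varepsilon\,\la\Lambda\mu,\mu\ra .$$

\begin{proposition}\label{bend}
For small $|\varepsilon|$ the metric $\hat g_\varepsilon$ is adapted, and its curvature is positive on $\mathcal G\setminus Z_1$. Its flats in {\rm(i)} have the form $(\alpha,\beta)\mapsto\gamma(\beta)c(\alpha)$, and their axis $n=\Ad_{\gamma(\beta)}\sigma_2$ satisfies $dn/d\beta=\varepsilon W(n)$.
\end{proposition}

\begin{proof}
Let $\gamma:\R\to G$ be any solution of
$$\gamma'\gamma^{-1}=n+\varepsilon\Lambda n,\qquad n=\Ad_\gamma\sigma_2 .$$
Then $n'=\varepsilon W(n)$.

The covectors $\xi,\eta$ of Section \ref{flats} are still dual to $\partial_\alpha$ and $K_{\sigma_2}$ with respect to $\hat g$. For real numbers $x,y$ consider the covector $\zeta=\gamma(\beta)\cdot(x\xi+y\eta)$ at $\gamma(\beta)c(\alpha)$. By (\ref{moments}) we have $\mu(\zeta)=\frac23yn$.

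Since the tori (\ref{tori}) are flats of $\hat g$, the Hamiltonian vector field of $\frac12\hat g^*$ at $\zeta$ is $x\,\partial_\alpha\zeta$ plus the infinitesimal action of $yn\in\g$. The Hamiltonian vector field of $\frac34\varepsilon\la\Lambda\mu,\mu\ra$ at $\zeta$ is the infinitesimal action of $\frac32\varepsilon\Lambda\mu(\zeta)=y\varepsilon\Lambda n$. The sum of the two is $x\,\partial_\alpha\zeta+y\,\partial_\beta\zeta$.

So along every line of direction $(x,y)$ the covector $\zeta$ follows the geodesic flow of $\hat g_\varepsilon$. It follows that $(\alpha,\beta)\mapsto\gamma(\beta)c(\alpha)$ is a flat whose coordinate fields are dual to $\gamma\xi$ and $\gamma\eta$. This proves (i).

Lemma \ref{stable} gives (ii) on a fixed neighbourhood of $Z_1$. Outside this neighbourhood the curvature of $\hat g$ has a positive lower bound, so that of $\hat g_\varepsilon$ is positive for small $|\varepsilon|$.
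\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\chi\geq0$ be a smooth function with compact support in $(0,\pi/4)$, and let $\lambda>0$. Both will be chosen below. The tensors
$$k'=-2\chi(\alpha)\,\psi(n)\,d\alpha^2,\qquad k''=-2(1-w^2)\,\hat g_\varepsilon$$
are smooth on $M$. On the flats of Proposition \ref{bend} we have $1-w^2=\sin^24\alpha$ and $|\partial_\alpha\wedge\partial_\beta|^2=2|\partial_\beta|^2$. So (\ref{L}) gives
$$Lk'=\varepsilon^2\,\frac{\chi\cdot W(W\psi)}{2|\partial_\beta|^2},\qquad Lk''=16\cos8\alpha .$$

We form $h_v$ and $k_v$ with respect to $\hat g_\varepsilon$ and consider the metrics
$$g_{\varepsilon,t}=\hat g_\varepsilon+t\varepsilon\,h_v+t^2\big(\varepsilon^2k_v+\lambda k'+\lambda\varepsilon^2k''\big).$$
For fixed $\varepsilon$ their first variation in $t$ vanishes on $Z_1$. By (c), their function $b$ is
$$b_\varepsilon=\varepsilon^2\Big(b_{\hat g_\varepsilon,v}+\lambda\,\frac{\chi\cdot W(W\psi)}{2|\partial_\beta|^2}+16\lambda\cos8\alpha\Big).$$
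As $\varepsilon\to0$ we have $|\partial_\beta|^2\to\frac23$. By continuity and Proposition \ref{gain}, $\varepsilon^{-2}b_\varepsilon$ therefore converges uniformly on $Z_1$ to
\begin{equation}\label{limit}
\la v,n\ra^2\,b_{\hat g,n}+\lambda\Psi,\qquad\text{where }\ \Psi=\tfrac34\,\chi\cdot W(W\psi)+16\cos8\alpha .
\end{equation}

Let $Z_0\subset Z_1$ be the compact set on which $\la v,n\ra=0$. There $W(W\psi)$ has a positive lower bound, by Lemma \ref{convex}. Moreover, $\cos8\alpha>0$ for $\alpha$ outside $[\pi/16,3\pi/16]$. We choose $\chi$ so large on this interval that $\Psi>0$ on $Z_0$, and hence on a neighbourhood of $Z_0$ in $Z_1$.

By Proposition \ref{remove}, the first term of (\ref{limit}) is nonnegative and has a positive lower bound outside this neighbourhood. We choose $\lambda$ so small that (\ref{limit}) is positive on all of $Z_1$. Then we fix $\varepsilon\ne0$ so small that Proposition \ref{bend} applies and $b_\varepsilon>0$.

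By (a), the metric $g_{\varepsilon,t}$ has positive curvature on a fixed neighbourhood of $Z_1$ for all small $t\neq0$. On the complement of this neighbourhood the curvature of $\hat g_\varepsilon$ has a positive lower bound. Hence $g_{\varepsilon,t}$ has positive sectional curvature for all sufficiently small $t\ne0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For $k\ge1$ let $N_k$ be the quotient of $S^5\times S^5$ by the circle subaction $z\cdot(x,y)=(zx,z^ky)$ of $T^2$. It is a simply connected principal circle bundle over $M$.

The classifying map $N_k\to\C P^\infty$ has homotopy fibre $S^5\times S^5$. So $H^4(N_k;\Z)\cong\Z$ is generated by $u^2$, where $u$ generates $H^2(\C P^\infty;\Z)$. The tangent bundle of $N_k$ is stably a sum of three line bundles with Chern class $u$ and three with Chern class $ku$. Hence
$$p_1(N_k)=3(1+k^2)\,u^2 .$$
Rational Pontrjagin classes are topological invariants ([No]), so the $N_k$ are pairwise non-homeomorphic.

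The fifth Postnikov section of $N_k$ is the homotopy fibre of the map
$$(u^3,k^3u^3):\C P^\infty\to K(\Z^2,6)$$
given by the Euler classes of the two sphere bundles. An automorphism of $\Z^2$ turns this map into $(u^3,0)$, so the section does not depend on $k$. For $i\ge6$ the groups $\pi_i(N_k)=\pi_i(S^5\times S^5)$ are finite, and each further Postnikov invariant lies in a finite group. Thus only finitely many ninth Postnikov sections occur. By Whitehead's theorem, a complex of dimension nine is determined up to homotopy by its ninth section. Therefore infinitely many of the $N_k$ are homotopy equivalent, and we call them $M_1,M_2,\dots$

Scale the metric of Theorem \ref{main} so that $2\delta\le\sec\le\frac12$ for some $\delta>0$. Give $M_j$ a connection metric over it. As the length of the fibres tends to zero, O'Neill's formulas show that the curvature tensor in adapted orthonormal frames converges uniformly to that of $M\times\R$. For sufficiently short fibres we obtain the asserted bounds.
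\end{proof}

\subsubsection*{\large References}
\begin{description}\small
\item{[Be]} A. L. Besse, {\it Einstein manifolds}, Springer, Berlin 1987.
\item{[BH]} S. Brendle, P.-K. Hung, {\it A metric on $S^2\times S^2$ with positive sectional curvature}, arXiv:2608.19068.
\item{[Ch]} J. Cheeger, {\it Some examples of manifolds of nonnegative curvature}, J. Diff. Geom. {\bf 8} (1973), 623--628.
\item{[De]} A. Dessai, {\it Topology of positively curved $8$-dimensional manifolds with symmetry}, Pacific J. Math. {\bf 249} (2011), 23--47.
\item{[DKT]} A. Dessai, S. Klaus, W. Tuschmann, {\it Nonconnected moduli spaces of nonnegative sectional curvature metrics on simply connected manifolds}, Bull. Lond. Math. Soc. {\bf 50} (2018), 96--107.
\item{[FW]} F. Fang, Y. Wu, {\it Positively curved metrics on $S^2\times S^2$ via 2nd variation}, arXiv:2612.15031.
\item{[GFL1]} S. Guo, E. X. Fang, J. Lu, {\it A metric with positive sectional curvature on $S^2\times S^3$}, arXiv:2608.22133.
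\item{[GFL2]} S. Guo, E. X. Fang, J. Lu, {\it A metric with positive sectional curvature on $S^3\times S^3$}, arXiv:2609.11980.
\item{[GG]} F. Galaz-Garc\'ia, {\it Positive sectional curvature on the exotic $8$-sphere and order-three homotopy $10$-spheres}, arXiv:2609.38126.
\item{[HLY]} Y.-H. He, Z. Liu, S.-T. Yau, {\it Positive sectional curvature on all smooth $7$-spheres}, arXiv:2609.29426.
\item{[KPT]} V. Kapovitch, A. Petrunin, W. Tuschmann, {\it Non-negative pinching, moduli spaces and bundles with infinitely many souls}, J. Diff. Geom. {\bf 71} (2005), 365--383.
\item{[M\"u]} M. M\"uter, {\it Kr\"ummungserh\"ohende Deformationen mittels Gruppenaktionen}, Dissertation, M\"unster 1987.
\item{[No]} S. P. Novikov, {\it Topological invariance of rational Pontrjagin classes}, Dokl. Akad. Nauk SSSR {\bf 163} (1965), 298--300.
\item{[Ot]} S. S. Ottenburger, {\it Geometric deformations and topology in positive sectional curvature}, arXiv:2612.13073.
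\item{[WZ]} M. Wang, W. Ziller, {\it Einstein metrics on principal torus bundles}, J. Diff. Geom. {\bf 31} (1990), 215--248.
\item{[Zi]} W. Ziller, {\it Examples of Riemannian manifolds with non-negative sectional curvature}, Surv. Differ. Geom. {\bf 11} (2007), 63--102.
\end{description}

\end{document}
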